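\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[$\ell^p$-cohomology and the exponent]
{On the dependence of $\ell^p$-cohomology on the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the exponents $p$ for which the $\ell^p$-cohomology of a group is nonzero in a given degree need not form finitely many intervals. In each degree $k\ge 4$, every effectively closed subset of $(1,\infty)$ is the set of such exponents for some group of type $F_\infty$. For a suitable group with a finite classifying space it is a Cantor set.
\end{abstract}

\maketitle

\section{\bf The Main result}

Let $G$ be a group of type $F_\infty$, i.e. a group having a classifying space with finite skeleta. Its (unreduced) $\ell^p$-cohomology is a quasi-isometry invariant, cf. \cite{G}, \S 8, and \cite{BR1}. Hence so are the sets
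\[S_k(G)=\{p\in(1,\infty):\ H^k(G;\ell^pG)\ne 0\}.\]
Since the work of P. Pansu and M. Gromov these sets have been described by means of critical exponents, at which the cohomology appears or disappears. This leads to the following question.

\subsection*{Question A}{\it Are there only finitely many critical exponents in each degree? In other words, is $S_k(G)$ always a finite union of intervals and points?}

In degree one this is so: $S_1(G)$ is empty or a half-line, whose endpoint is the exponent studied in \cite{P1}. For a cocompact lattice in real hyperbolic $n$-space and $2\le k\le n-1$, the set $S_k(G)$ is an interval with endpoints $(n-1)/k$ and $(n-1)/(k-1)$, cf. \cite{P2}.

M. Bourdon and B. R\'emy \cite{BR1}, \cite{BR2} found intervals of vanishing and of nonvanishing for semisimple groups. A. L\'opez Neumann \cite{L} treated Fuchsian buildings in degree two. He compares the expected dependence on $p$ to the dependence of Hausdorff measure on the dimension.

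We have not seen Question A stated as a formal conjecture, but all computations known to us agree with a positive answer. It is a special case of a realization problem:

\subsection*{Question B}{\it Which subsets of $(1,\infty)$ have the form $S_k(G)$?}

There are only countably many groups of type $F_\infty$, so most sets do not occur. A set $S\subset(1,\infty)$ is {\it effectively closed} if its complement is the union of a computable sequence of open intervals with rational endpoints. Empty intervals are allowed. Effectively closed subsets of $[0,1]$ are defined similarly.

We show that all these sets occur, which answers Question A in the negative in every degree $k\ge 3$.

\begin{theorem}\label{thm1}
Let $S\subset(1,\infty)$ be effectively closed and let $k\ge 4$. There is a group $G$ of type $F_\infty$ such that $H^k(G;\ell^pG)$ is zero for $p\notin S$ and is non-Hausdorff for $p\in S$. In particular $S_k(G)=S$. For $k=3$ there is a group of type $F_\infty$ for which the same conclusions hold in the range $p>2$.
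\end{theorem}

For instance, $S_k(G)$ can be a single computable number, or the middle-thirds Cantor set in $[3,4]$. It can also be a non-recursive set of integers. Thus, for one fixed group, no algorithm decides for which integers $p$ the space $H^k(G;\ell^pG)$ vanishes.

The groups of Theorem \ref{thm1} have infinite cohomological dimension. Question A has a negative answer for groups of type $F$ (those with a finite classifying space) as well.

\begin{theorem}\label{thm2}
For every $k\ge 4$ there is a group $G$ of type $F$ such that $S_k(G)$ is a Cantor set.
\end{theorem}

These results do not answer Question B in full, since $S_k(G)$ need not be closed. They also leave open Question A in degree two, and its analog for reduced cohomology.

Both Theorems will be deduced from statements about matrices. A {\it matrix complex} $C$ over a group $\Lambda$ is a finite sequence of matrices $d^j$ over $\Q[\Lambda]$ with $d^{j+1}d^j=0$. For a left $\Q[\Lambda]$-module $V$ it gives a cochain complex $d^j:V^{n_j}\to V^{n_{j+1}}$, whose cohomology we denote by $H^j(C;V)$.

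\begin{theorem}\label{thm3}
Let $\Lambda$ be a group of type $F_\infty$ (respectively, of type $F$) and let $C=(d^0,d^1)$ be a matrix complex over $\Lambda$. Suppose that $k\ge4$, or that $k=3$ and $d^1=0$. Then $\Lambda$ is a subgroup of a group $G$ of type $F_\infty$ (respectively, of type $F$) such that for every $1<p<\infty$ there is a continuous linear bijection
\[H^1(C;\ell^pG)\to H^k(G;\ell^pG).\]
\end{theorem}

Theorem \ref{thm3} is proved in the Appendix. We use the method of M. Farber and S. Weinberger \cite{FW}: start with a product of free groups, which has no cohomology in low degrees, and attach cells along prescribed matrices. The resulting space is converted into a group by a graph-wreath product, cf. \cite{KM}. The computation for this group follows that of M. Davis and B. Okun \cite{DO} for graph products.

The matrices have two ingredients. The dependence on $p$ comes from the classical $\ell^p$-spectrum of a regular tree, cf. \cite{FP}. The set $S$ is encoded in the group ring of a wreath product. The use of such rings to carry combinatorial data and computations is due to T. Austin \cite{A} and \L. Grabowski \cite{Gr}.

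\section{\bf Proofs of Theorems 1 and 2}

{\bf A.} Throughout, $1<p<\infty$ and $1/p+1/p'=1$. Functions are complex valued, and $\ell^1G$ acts on $\ell^pG$ by left convolution. We write $r\mapsto r^\ast$ for the linear anti-automorphism induced by $g\mapsto g^{-1}$. The transpose of $r^\ast$, acting on $\ell^pG$, is $r$, acting on $\ell^{p'}G$.

If $\Gamma_1\times\dots\times\Gamma_n$ is a subgroup of $G$, a choice of coset representatives gives
\[\ell^pG=\ell^p(\Gamma_1\times\dots\times\Gamma_n\times\Xi)\]
for a set $\Xi$. Any bounded operator on $\ell^p\Gamma_i$ then acts boundedly on $\ell^pG$ in the $i$-th variable. Operators acting in different variables commute.

We regard a single matrix as a complex in degrees $0$ and $1$. If the entries of one matrix complex commute with those of another, their tensor product is again a matrix complex.

Let $T_i$ be a matrix over $\Gamma_i$ for $i=1,\dots,r$, and let $C$ be a matrix complex over the product of the remaining factors. We will use the following {\it splitting principle}.

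Suppose that each $T_i$ has a bounded right inverse, acting in the $i$-th variable. Then $T_i$ is the direct sum of an isomorphism and of $\ker T_i$, placed in degree $0$. This splitting is respected by operators in the other variables. Hence $T_1\otimes\dots\otimes T_r\otimes C$, with coefficients in $\ell^pG$, is the topological direct sum of a contractible complex and of $C$ with coefficients in the common kernel of the $T_i$.

If instead each $T_i$ has a bounded left inverse $h_i$ in the $i$-th variable, the same holds with the common kernel of the $h_i$, and with $C$ shifted up by $r$ degrees.

{\bf B. An operator on the tree.} Let $F$ be the free group of rank $5$, and let $A\in\Z[F]$ be the sum of the generators and their inverses. Put
\[\Delta(z)=1-zA+9z^2,\qquad \tau(p)=\min\{9^{-1/p},\,9^{-1/p'}\}.\]
Note that $\tau(p)=\tau(p')$, and that $\tau$ maps each of the intervals $(1,2]$ and $[2,\infty)$ homeomorphically onto $(1/9,1/3]$.

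\begin{lemma}\label{tree}
The operator $\Delta(z)$ on $\ell^pF$ has the following properties.
\begin{enumerate}
\item[(a)] For $z\in(0,1/3]$, $z\ne\tau(p)$, it has a bounded right inverse $h(z)$ if $p\ge2$, and a bounded left inverse $h(z)$ if $p\le 2$. The operator $h(z)$ depends smoothly on $z$, and is a two-sided inverse for $z<\tau(p)$.
\item[(b)] If $p\le 2$, then $\Delta(\tau(p))$ is not bounded below.
\item[(c)] $\Delta(1/3)$ has a nonzero kernel for $p>2$ and a nonzero cokernel for $p<2$. It is injective for $p=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
$A$ is the adjacency operator of the $10$-regular tree. Fix an end of the tree, so that each vertex has one parent and nine children. Let $(Uf)(x)$ be the value of $f$ at the parent of $x$, and let $(Df)(x)$ be the sum of the values of $f$ at the children of $x$. Then
\[A=U+D,\quad DU=9,\quad \|Uf\|=9^{1/p}\|f\|,\quad \|D\|\le 9^{1/p'},\]
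and therefore
\[\Delta(z)=(1-zD)(1-zU).\]

(a) For $z<\tau(p)$ both factors are invertible. Let $\tau(p)<z\le1/3$. If $p>2$, then $\|zU\|<1$ and $\|U/9\|=\tau(p)<z$, and we take
\[h(z)=(1-zU)^{-1}(U/9)(U/9-z)^{-1}.\]
If $p<2$, then $\|zD\|<1$ and $\|D/9\|\le\tau(p)<z$, and we take
\[h(z)=(D/9-z)^{-1}(D/9)(1-zD)^{-1}.\]

(b) Here $J=\tau(p)U$ is an isometry. If $\delta$ is a point mass, the vectors $J^j\delta$ have disjoint supports. So $f_n=\sum_{j<n}J^j\delta$ has norm $n^{1/p}$, whereas $(1-J)f_n=\delta-J^n\delta$ stays bounded.

(c) Let $p>2$, so that $1-U/3$ is invertible. Choose $g\ne0$ with $Dg=0$ and put $f=\sum_{j\ge0}(U/3)^jg\ne 0$. Then $Df=3f$, and hence $(1-U/3)^{-1}f$ lies in the kernel of $\Delta(1/3)$. The case $p<2$ follows by transposition.

For $p=2$ the operator $D$ is adjoint to $U$, so $\Delta(1/3)f=0$ implies $f=Uf/3$. Then $\sum|f|^2$ is the same on each of the infinitely many horocycles centered at the chosen end, which forces $f=0$.
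\end{proof}

{\bf C.} For a group element $g$ we write
\[\bar g=(2+g+g^{-1})/4.\]
Let $g_1,\dots,g_n$ be a basis of a free abelian group and let $f$ be a smooth function on $[0,1]^n$. The Fourier transforms of the $\bar g_i$ map the $n$-torus onto $[0,1]^n$, and a smooth function on a torus has an absolutely convergent Fourier series. Hence $f(\bar g_1,\dots,\bar g_n)$ is a well defined element of $\ell^1(\Z^n)$. It is fixed by $\ast$, and this substitution is a ring homomorphism.

Let $N$ be a countable group, $w\in N$ a central element of infinite order, and $r_1,r_2\in\Q[N]$. We say that $(N,w,r_1,r_2)$ {\it detects} a closed set $E\subset[0,1]$ if:
\begin{enumerate}
\item[(i)] for each $x\in[0,1]\setminus E$ there are a smooth function $\psi$ on $[0,1]$, equal to $1$ near $x$, and elements $s_1,s_2\in\ell^1N$ with $\psi(\bar w)=s_1r_1+s_2r_2$;
\item[(ii)] for each $x\in E$ and each $p$ there are unit vectors $v_n\in\ell^pN$ such that $r_1v_n$, $r_2v_n$ and $(\bar w-x)v_n$ tend to zero;
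\item[(iii)] $r_1$ is injective on $\ell^2N$.
\end{enumerate}

Given these data, fix a rational number $\beta\in(1/9,1/3]$ and put
\[z(x)=1/9+(\beta-1/9)x.\]
Let $F_0,\dots,F_3$ be copies of $F$, with corresponding elements $\Delta_i(z)$. We consider the following matrices over $F_0\times F_1\times F_2\times F_3\times N$:
\[T_0=\Delta_0(z(\bar w)),\qquad T_i=\Delta_i(1/3)\quad (i=1,2,3),\]
\[R=\begin{pmatrix}r_1\\ r_2\end{pmatrix},\qquad R^\ast=(r_1^\ast,\ r_2^\ast).\]
Since $w$ is central, we can form the matrix complexes
\[K^+=T_1\otimes T_2\otimes T_3\otimes T_0\otimes R^\ast,\qquad K^-=T_1\otimes T_2\otimes T_3\otimes T_0\otimes R.\]
The last two factors compare $\tau(p)$ with the set $z(E)$. The first three separate $p$ from $p'$.

{\bf D. Proposition.} {\it Let $G$ be a group containing $F^4\times N$, and let $p\ne2$.
\begin{enumerate}
\item[(a)] $H^2(K^+;\ell^pG)$ is non-Hausdorff if $p>2$ and $\tau(p)\in z(E)$. Otherwise it is zero.
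\item[(b)] $H^4(K^-;\ell^pG)$ is non-Hausdorff if $p<2$ and $\tau(p)\in z(E)$. Otherwise it is zero.
\end{enumerate}
If $\beta<1/3$, both spaces also vanish for $p=2$.}

\begin{proof}
We begin with two observations. First, {\it $T_0$ and $R$ are injective on $\ell^pG$ for $p\le2$.} It suffices to consider $p=2$. For $R$ this is (iii). The Fourier transform in $w$ turns $T_0$ into a direct integral of operators $\Delta(z)$ with $0<z\le1/3$, and these are injective by Lemma \ref{tree}.

Secondly, suppose that $\tau(p)\notin z(E)$. If $\tau(p)=z(x)$ for some $x\in[0,1]$, then $x\notin E$, and we choose $\psi$ and $s=(s_1,s_2)$ as in (i). If there is no such $x$, we put $\psi=0$ and $s=0$. In both cases $y\mapsto(1-\psi(y))h(z(y))$ is a smooth function on $[0,1]$ with values in the bounded operators on $\ell^pF_0$. Substitute $y=(2+\zeta+\zeta^{-1})/4$, where $|\zeta|=1$. We obtain a Fourier series $\sum h_n\zeta^n$ with $\sum\|h_n\|<\infty$. Put $h=\sum h_nw^n$ and $\Psi=\psi(\bar w)$. Then $h$ commutes with $R$, the row $s$ commutes with $T_0$, and
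\begin{equation}\label{inv}
\begin{gathered}
sR=\Psi=R^\ast s^\ast,\\
T_0h=1-\Psi\quad\text{if } p\ge2,\qquad hT_0=1-\Psi\quad\text{if } p\le2.
\end{gathered}
\end{equation}

If $p=2$ and $\beta<1/3$, then $\Psi=0$. So $T_0$ is invertible and both complexes are contractible.

{\it The case $p>2$.} Apply the splitting principle to $T_1,T_2,T_3$. It replaces $K^+$ and $K^-$ by $T_0\otimes R^\ast$ and $T_0\otimes R$, with coefficients in
\[V=\ell^p(F_0\times N;W),\]
where $W\subset\ell^p(F_1\times F_2\times F_3\times\Xi)$ is the common kernel of $T_1,T_2,T_3$. By Lemma \ref{tree}(c) we have $W\ne0$. All operators in (\ref{inv}) preserve $V$. The new complexes lie in degrees $0,1,2$. So $H^4(K^-;\ell^pG)=0$, and $H^2(K^+;\ell^pG)$ is the cokernel of
\begin{equation}\label{row}
(T_0,\ r_1^\ast,\ r_2^\ast):V^3\to V.
\end{equation}
If $\tau(p)\notin z(E)$, this map is onto by (\ref{inv}).

Suppose that $\tau(p)=z(x)$ with $x\in E$. By Lemma \ref{tree}(b) there are unit vectors $f_n\in\ell^{p'}F_0$ with $\Delta_0(z(x))f_n\to0$. Let $v_n\in\ell^{p'}N$ be as in (ii). The difference $T_0-\Delta_0(z(x))$ is a multiple of $\bar w-x$, and hence
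\begin{equation}\label{approx}
T_0(f_n\otimes v_n)\to0,\qquad R(f_n\otimes v_n)\to0.
\end{equation}
Let $\omega$ be a functional of norm one on $W$. The functionals $f_n\otimes v_n\otimes\omega$ on $V$ have norm one, and by (\ref{approx}) their compositions with (\ref{row}) tend to zero in norm. By the open mapping theorem, (\ref{row}) is not onto.

On the other hand, $T_0=T_0^\ast$ is injective on $\ell^{p'}(F_0\times N)$. So it has dense image in $\ell^p(F_0\times N)$, and therefore in $V$. Thus the cokernel of (\ref{row}) is non-Hausdorff.

{\it The case $p<2$.} The splitting principle now gives the same two complexes, shifted to degrees $3,4,5$. The coefficients are again of the form $V=\ell^p(F_0\times N;W)\subset\ell^pG$, with $W\ne0$ by Lemma \ref{tree}(c). So $H^2(K^+;\ell^pG)=0$. The space $H^4(K^-;\ell^pG)$ consists of the pairs $(u,y)\in V\oplus V^2$ with
\[Ru=T_0y,\]
taken modulo the pairs $(T_0v,Rv)$.

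Suppose that $\tau(p)\notin z(E)$, and let $(u,y)$ be such a pair. For $v'=hu$ we obtain from (\ref{inv})
\[Rv'=hT_0y=(1-\Psi)y,\qquad RT_0v'=(1-\Psi)T_0y=R(1-\Psi)u.\]
Since $R$ is injective, $T_0v'=(1-\Psi)u$. Similarly, for $v''=sy$ we have
\[T_0v''=sRu=\Psi u,\qquad T_0Rv''=\Psi Ru=T_0\Psi y,\]
and so $Rv''=\Psi y$. Hence $(u,y)$ is the coboundary of $v'+v''$.

Suppose that $\tau(p)\in z(E)$. Then (\ref{approx}) holds for suitable unit vectors $f_n\in\ell^pF_0$ and $v_n\in\ell^pN$. Tensoring them with a nonzero vector of $W$, we see that the injective map $v\mapsto(T_0v,Rv)$ is not bounded below on $V$. Its image is therefore not closed, and the cohomology is non-Hausdorff.
\end{proof}

{\bf E.} It remains to construct detecting data. Condition (iii) holds whenever $r_1$ is a nonzero element of the group ring of a free abelian subgroup, because its Fourier transform is then nonzero almost everywhere. For (ii) we use the following standard transference argument.

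\begin{lemma}\label{transfer}
Let $N$ be a countable amenable group, $\rho$ an isometric representation of $N$ on $\ell^p(\Z)$, and $q_1,\dots,q_l\in\C[N]$. If $\sum_i\|\rho(q_i)v\|^p<\varepsilon$ for some unit vector $v$, then $\sum_i\|q_if\|^p<\varepsilon$ for some unit vector $f\in\ell^pN$.
\end{lemma}

\begin{proof}
Let $\Phi\subset N$ be a F\o lner set. Put $f(g)=\rho(g^{-1})v$ for $g\in\Phi$ and $f(g)=0$ otherwise. Then $\|f\|^p=|\Phi|$, and $(q_if)(g)=\rho(g^{-1})\rho(q_i)v$ at all points of $\Phi$ away from its boundary. For a sufficiently invariant $\Phi$ we get $\sum_i\|q_if\|^p<\varepsilon\|f\|^p$. The space $\ell^p(N;\ell^p(\Z))$ is an $\ell^p$-sum of copies of $\ell^pN$, so some coordinate of $f$ satisfies the same inequality.
\end{proof}

Next we describe an effectively closed set by one polynomial. This is a version of the known simulation of machines by piecewise linear maps, cf. \cite{KCG}.

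\begin{lemma}\label{poly}
Let $E\subset[0,1]$ be effectively closed. There are an integer $m$ and a nonzero polynomial $Y(x,y,y')$ with rational coefficients, where $x\in[0,1]$ and $y,y'\in[0,1]^m$, such that:
\begin{enumerate}
\item[(a)] $Y(x,y,y')=0$ implies $y_1\in\{0,1\}$ and $y_1'=1$;
\item[(b)] $x\in E$ if and only if there is an infinite sequence $y^0,y^1,\dots$ in $[0,1]^m$ with $y^0_1=0$ and $Y(x,y^n,y^{n+1})=0$ for all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_1,I_2,\dots$ be a computable sequence of rational open intervals with $E=[0,1]\setminus\bigcup I_n$. Consider the program which at stage $n$ reads a binary digit $d_n$, and halts if the closed dyadic interval determined by $d_1,\dots,d_n$ lies in one of $I_1,\dots,I_n$. It runs forever if and only if $\sum d_n2^{-n}\in E$.

Counter machines compute all computable functions \cite{M}. Hence the program can be written with finitely many counters, initially zero, and finitely many instructions of four kinds:
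\begin{itemize}
\item add one to a counter;
\item branch according to whether a counter is zero, subtracting one if it is not;
\item read a digit and branch according to its value;
\item halt.
\end{itemize}

Label the instructions by distinct rational numbers in $[0,1]$. A state will be recorded as a point $y$ with $y_1=1$. Here $y_2$ is the label of the current instruction, $y_3$ is the number formed by the unread digits, and each further coordinate is $2^{-c}$, where $c$ is the value of a counter.

There are finitely many types of steps $y\to y'$, and each is a system of rational linear equations. The starting step is
\[y_1=0,\qquad y'=(1,\lambda_0,x,1,\dots,1),\]
where $\lambda_0$ is the first label. Every other step requires $y_1=y_1'=1$ and prescribes the labels $y_2,y_2'$. It also imposes one of the conditions
\[y_i'=y_i/2,\qquad y_i=y_i'=1,\qquad y_i'=2y_i,\qquad y_3'=2y_3-d\quad(d=0,1),\]
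and leaves the remaining coordinates unchanged. The halting instruction admits no step.

Since $y'\in[0,1]^m$, only a positive counter can be decreased, and the digits read always form the beginning of a binary expansion of $x$. Let $Y$ be the product, over all types of steps, of the sums of squares of the corresponding equations. Then (a) and (b) hold.
\end{proof}

{\bf F.} We claim that {\it every effectively closed set $E\subset[0,1]$ is detected in a group $N=\Z\times(\Z^m\wr\Z)$.}

Take $m$ and $Y$ from Lemma \ref{poly}. Let $w$ generate the first factor of $N$. Let $a=(a_1,\dots,a_m)$ be a basis of one copy of $\Z^m$, let $t$ be the shift, and put $b_i=t^{-1}a_it$. Fix a smooth function $\chi$ on $[0,1]$ which equals $1$ near $0$ and vanishes on $[1/2,1]$. Choose a rational number $\theta\in(0,1)$ with
\begin{equation}\label{theta}
\theta\,\|1-\chi(\bar a_1)\|_{\ell^1}<1,
\end{equation}
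and define
\[r_1=Y(\bar w,\bar a,\bar b),\qquad r_2=\bar a_1(1-\theta t).\]
Condition (iii) holds, since $r_1\ne0$ and $w,a_i,b_i$ form a basis of a free abelian subgroup.

To prove (ii), let $x\in E$ and let $y^0,y^1,\dots$ be as in Lemma \ref{poly}(b). Define an isometric representation $\rho$ on $\ell^p(\Z)$, with basis $e_n$, as follows. The element $t$ sends $e_n$ to $e_{n+1}$. The element $w$ acts by a scalar of modulus one such that $\rho(\bar w)=x$. The $a_i$ act diagonally, by scalars of modulus one such that $\rho(\bar a_i)e_n=y_i^ne_n$ for $n\ge0$. Then $\rho(\bar b_i)e_n=y_i^{n+1}e_n$ for $n\geq 0$. The vector $\xi=\sum_{n\ge0}\theta^ne_n$ satisfies
\[\rho(r_1)\xi=0,\qquad \rho(r_2)\xi=\rho(\bar a_1)e_0=0,\qquad \rho(\bar w-x)\xi=0.\]
Now (ii) follows from Lemma \ref{transfer}.

To prove (i), let $v$ be the class of $1$ in the left $\ell^1N$-module
\[\ell^1N/(\ell^1N\,r_1+\ell^1N\,r_2).\]
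Given $x_0\notin E$, we need a function $\psi$, equal to $1$ near $x_0$, with $\psi(\bar w)v=0$. Note that the relation $r_2v=0$ can be written as
\begin{equation}\label{shift}
\bar b_1v=\theta^{-1}t^{-1}\bar a_1v.
\end{equation}

Let $Q_n\subset[0,1]^{1+m}$ be the compact set of all $(x,y)$ for which there are points $y=y^0,y^1,\dots,y^n$ of $[0,1]^m$ with $Y(x,y^j,y^{j+1})=0$ for $j<n$. We show by induction on $n$ that, for smooth $f$,
\begin{equation}\label{kill}
\supp f\cap Q_n=\emptyset\quad\text{implies}\quad f(\bar w,\bar a)v=0.
\end{equation}
For $n=0$ the hypothesis means that $f=0$. Suppose that $\supp f$ misses $Q_{n+1}$. Then the compact set
\[\{(x,y'):\ Y(x,y,y')=0\ \text{for some } y \text{ with } (x,y)\in\supp f\}\]
misses $Q_n$. Let $g$ be a real smooth function which equals $1$ on this set and whose support misses $Q_n$. By (\ref{shift}) and the induction hypothesis,
\[g(\bar w,\bar b)\,\bar b_1v=\theta^{-1}t^{-1}\bar a_1\,g(\bar w,\bar a)v=0.\]
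Hence the function
\[P(x,y,y')=Y(x,y,y')^2+\big(g(x,y')y_1'\big)^2\]
satisfies $P(\bar w,\bar a,\bar b)v=0$. By Lemma \ref{poly}(a) and the choice of $g$, it is positive whenever $(x,y)\in\supp f$. Thus $f$ is a smooth multiple of $P$, and (\ref{kill}) follows.

Now let $x_0\notin E$. By Lemma \ref{poly}(b) and compactness, some $Q_n$ with $n\ge1$ contains no point with $x=x_0$ and $y_1=0$. The same is then true for all $x$ in a neighborhood of $x_0$. Choose $\psi$ supported in this neighborhood and equal to $1$ near $x_0$. Since $y_1\in\{0,1\}$ on $Q_n$, the support of $\psi(x)\chi(y_1)$ misses $Q_n$. So, by (\ref{kill}), the element $u=\psi(\bar w)v$ satisfies $\chi(\bar a_1)u=0$.

We also have $r_2u=0$, because $w$ is central. As $1-\chi(y_1)$ is a smooth multiple of $y_1$, it follows that
\[u=(1-\chi(\bar a_1))u=\theta(1-\chi(\bar a_1))\,t\,u.\]
By (\ref{theta}), the element $1-\theta(1-\chi(\bar a_1))t$ is invertible in $\ell^1N$. Hence $u=0$, which proves (i).

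{\bf G.} We claim that {\it some Cantor set $E\subset(0,1)$ is detected in $N=\Z\times\mathcal H$, where $\mathcal H$ is the integral Heisenberg group.}

Let $w$ generate $\Z$. Let $u,v$ be the standard generators of $\mathcal H$ and let $c$ be their commutator. Put
\[M=u+u^{-1}+v+v^{-1},\qquad r_1=5c^2-6c+5,\qquad r_2=M-(10\bar w-5).\]
The roots $(3\pm4i)/5=e^{\pm2\pi i\alpha}$ of $5X^2-6X+5$ are not algebraic integers, so $\alpha$ is irrational. We use three known results.
\begin{enumerate}
\item[(1)] The spectrum $\Sigma\subset[-4,4]$ of the almost Mathieu operator
\[f(n)\mapsto f(n+1)+f(n-1)+2\cos(2\pi n\alpha)f(n)\]
on $\ell^2(\Z)$ is a Cantor set, for every irrational $\alpha$ (A. Avila and S. Jitomirskaya \cite{AJ}).
\item[(2)] The irrational rotation $C^\ast$-algebra is simple. Hence $M$ has spectrum $\Sigma$ in every nonzero unitary representation in which $c$ acts as $e^{\pm2\pi i\alpha}$.
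\item[(3)] For a discrete nilpotent group $N$ the algebra $\ell^1N$ is symmetric (A. Hulanicki \cite{H}). Hence its elements have the same spectrum in $\ell^1N$ as in $C^\ast(N)$.
\end{enumerate}
Let $E=\{x:\ 10x-5\in\Sigma\}$. Condition (iii) holds, as $r_1$ is a nonzero polynomial in $c$.

Let $x_0\notin E$. Choose real smooth functions $\psi,\psi_1$ such that $\psi=1$ near $x_0$, $\psi_1=0$ on $\supp\psi$, and $\psi_1=1$ on $E$. Consider
\[P=r_1^\ast r_1+r_2^2+\psi_1(\bar w)^2.\]
In an irreducible unitary representation $c$ and $w$ are scalars, and by (2) at least one of the three nonnegative summands of $P$ is invertible. So $P$ is invertible in $C^\ast(N)$, and by (3) in $\ell^1N$. We obtain
\[\psi(\bar w)=P^{-1}\psi(\bar w)(r_1^\ast r_1+r_2^2),\]
which is (i).

Let $x\in E$. Define $\rho$ on $\ell^p(\Z)$ by letting $u$ act as the shift, $v$ as multiplication by $e^{2\pi in\alpha}$, and $w$ as a scalar of modulus one with $\rho(\bar w)=x$. Then $\rho(r_1)=0$, and $\rho(r_2)$ is a symmetric matrix.

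If $\rho(r_2)$ were invertible on $\ell^p(\Z)$, it would be invertible on $\ell^{p'}(\Z)$. The two inverses would agree on the smaller space, so by interpolation $\rho(r_2)$ would be invertible on $\ell^2(\Z)$, contrary to $x\in E$. Thus $0$ lies in its spectrum on $\ell^p(\Z)$. This spectrum is real by (3), so $0$ is a boundary point of it and therefore an approximate eigenvalue. Lemma \ref{transfer} gives (ii).

{\bf H.} We can now prove Theorem \ref{thm2}. Take the data of {\bf G} and $\beta=1/4$. The group $\Lambda=F^4\times\Z\times\mathcal H$ is of type $F$. Apply Theorem \ref{thm3} to the part of $K^+$ in degrees $1,2,3$. By Proposition {\bf D}, the resulting group has
\[S_k(G)=\{p>2:\ \tau(p)\in z(E)\}.\]
Since $z(E)\subset(1/9,1/4)$, this set is homeomorphic to $E$. \qed

{\bf I.} Finally we prove Theorem \ref{thm1}. If $2\in S$, put $\beta=1/3$. Otherwise $S$ misses a neighborhood of $2$, and we choose a rational $\beta\in(1/9,1/3)$ with $\tau(S)\subset(1/9,\beta]$. Define subsets of $[0,1]$ by
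\[E^+=\{0\}\cup z^{-1}\big(\tau(S\cap[2,\infty))\big),\qquad E^-=\{0\}\cup z^{-1}\big(\tau(S\cap(1,2])\big).\]
They are effectively closed, because both branches of $\tau^{-1}$ are computable. The point $0$ has no effect, since $z(0)=1/9$ is not a value of $\tau$. By {\bf F}, the sets $E^\pm$ are detected in groups $N^\pm$ of the form $\Z\times(\Z^m\wr\Z)$.

Thompson's group $\mathcal T$ of dyadic piecewise linear homeomorphisms of $[0,1]$ is of type $F_\infty$ \cite{BG}, and it contains $N^+$ and $N^-$. Indeed, take $t$ supported in $[0,1/2]$ and an interval whose translates under the powers of $t$ are disjoint. Then take nontrivial elements $a_i$ with disjoint supports in this interval, and a nontrivial $w$ supported in $[1/2,1]$.

Put $\Lambda=F^4\times\mathcal T$. Over $\Lambda$ we have the complex $K^+$ built from $E^+$, the complex $K^-$ built from $E^-$, and the complex $K^0=T_1\otimes T_2$.

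By the splitting principle, $H^1(K^0;\ell^pG)=0$ for $p\ne2$ and any $G\supset\Lambda$. For $p=2$ the first differential of $K^0$ is injective and not bounded below, by Lemma \ref{tree}(b) and (c). So $H^1(K^0;\ell^2G)$ is non-Hausdorff.

Let $C$ be the direct sum of the following complexes, each placed in degrees $0,1,2$:
\begin{itemize}
\item the part of $K^+$ in degrees $1,2,3$;
\item the part of $K^-$ in degrees $3,4,5$;
\item the complex $K^0$, if $2\in S$.
\end{itemize}
By Proposition {\bf D} and the preceding paragraph, for every $G\supset\Lambda$ the space $H^1(C;\ell^pG)$ is zero for $p\notin S$ and non-Hausdorff for $p\in S$. A non-Hausdorff space admits no continuous injection into a Hausdorff space. Hence the group given by Theorem \ref{thm3} has the required properties for $k\ge4$.

For $k=3$ take $d^0=(T_0,r_1^\ast,r_2^\ast)$, built from $E^+$, and $d^1=0$. The discussion of the map (\ref{row}) applies equally to $V=\ell^pG$. It shows that, for $p>2$, the cokernel of $d^0$ is zero if $p\notin S$ and non-Hausdorff if $p\in S$. We conclude again by Theorem \ref{thm3}. \qed

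\section*{\bf Appendix: From matrix complexes to groups}

Here we prove Theorem \ref{thm3}. Multiplying $d^0$ and $d^1$ by a positive integer, we may assume that their entries lie in $\Z[\Lambda]$. Put
\[H=F^{k+1},\qquad \pi=H\times\Lambda.\]

\subsection*{1. Products of free groups}

\begin{lemma}\label{vanish}
If a subgroup $\Gamma$ of a group $G$ has a direct factor isomorphic to $H$, then $H^j(\Gamma;\ell^pG)=0$ for all $j\le k$ and $1<p<\infty$.
\end{lemma}

\begin{proof}
The cohomology of $F$ is computed by the column with entries $g_i-1$, where the $g_i$ are the free generators. We have
\[\sum_i(g_i^{-1}-1)(g_i-1)=10-A=9\Delta(1/9),\]
which is invertible on $\ell^pF$ by Lemma \ref{tree}(a). So this column has a bounded left inverse. The cohomology of $H$ is computed by the tensor product of $k+1$ such columns, and by the splitting principle it vanishes in degrees $\le k$. The Hochschild--Serre spectral sequence gives the same for $\Gamma$.
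\end{proof}

\subsection*{2. Attaching cells}
For a free $\pi$-complex $X$ and a $\pi$-module $V$ we write $H^\ast_\pi(X;V)$ for the cohomology of $\Hom_\pi(C_\ast(X),V)$.

\begin{lemma}\label{cells}
There is a flag simplicial complex $L$ with a free cocompact $\pi$-action such that, for every group $G\supset\pi$ and every $p$, there is a continuous linear bijection
\[H^1(C;\ell^pG)\to H^{k-1}_\pi(L;\ell^pG).\]
\end{lemma}

\begin{proof}
Let $B$ be the universal covering of the $(k+1)$-skeleton of a $K(\pi,1)$ with finite skeleta. It is $k$-connected. Let $n_0,n_1,n_2$ be the ranks of $C$, where we take $n_2=0$ if $k=3$.

Form $X_1$ by attaching $n_0$ spheres of dimension $k-2$ at each point of one orbit of vertices of $B$. Then $H_{k-2}(X_1)=\Z[\pi]^{n_0}$, and every class is spherical. Form $X_2$ by attaching $n_1$ free orbits of $(k-1)$-cells along the rows of $d^0$. If $k=3$, put $X=X_2$.

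If $k\ge4$, the rows of $d^1$ are elements of $H_{k-1}(X_2,B)=H_{k-1}(X_2)$. The space $X_2$ is $(k-3)$-connected with $k-2\ge2$, so its Hurewicz homomorphism is onto in degree $k-1$. We form $X$ by attaching $n_2$ free orbits of $k$-cells along these classes.

The relative cochain complex of $(X,B)$ is $C$, placed in degrees $k-2$, $k-1$, $k$. By Lemma \ref{vanish}, $H^j_\pi(B;\ell^pG)=H^j(\pi;\ell^pG)=0$ for $j\le k$. Hence the natural map
\[H^1(C;\ell^pG)=H^{k-1}_\pi(X,B;\ell^pG)\to H^{k-1}_\pi(X;\ell^pG)\]
is bijective.

Replace $X/\pi$ by a homotopy equivalent finite simplicial complex, and let $L$ be the barycentric subdivision of the corresponding $\pi$-covering. All cochain maps involved are given by finite matrices over $\Z[\pi]$, so they are continuous.
\end{proof}

\subsection*{3. The group}
Let $H_L$ be the graph product of copies $H_v$ of $H$, indexed by the vertices of $L$. This is their free product modulo the relations $[H_v,H_{v'}]=1$ for adjacent $v,v'$. The group $\pi$ permutes the factors, and we define
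\[G=H_L\rtimes\pi.\]

For a simplex $\sigma$ of $L$, possibly empty, put $H_\sigma=\prod_{v\in\sigma}H_v$. Let $\Omega$ be the order complex of the set of all cosets $gH_\sigma\subset H_L$, ordered by inclusion. For a finite flag complex $L$ this is the standard realization of a right-angled building, and it is contractible by a theorem of M. Davis \cite{D}. Our $\Omega$ is the increasing union of the complexes associated with finite full subcomplexes of $L$, so it is contractible too.

The group $G$ acts on $\Omega$ cocompactly. It preserves the order, so the stabilizer of a simplex fixes it pointwise. Every simplex is a translate of a chain
\[H_{\sigma_0}\subset H_{\sigma_1}\subset\dots\subset H_{\sigma_j}.\]
The group $\pi$ acts freely on the nonempty simplices of $L$. Hence the stabilizer of this chain is $H_{\sigma_0}$, with one exception: the vertex $H_\emptyset$ has stabilizer $\pi$.

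A group acting in this way on a contractible complex, with compact quotient, is of type $F_\infty$ (respectively, $F$) if all stabilizers are, cf. \cite{Ge}, \S 7.3. Thus $G$ has the required finiteness property.

\subsection*{4. Proof of Theorem \ref{thm3}}
Let $\Omega_s\subset\Omega$ be the subcomplex of simplices with nontrivial stabilizer. Each of these stabilizers has a direct factor isomorphic to $H$. By Lemma \ref{vanish} and the spectral sequence of equivariant cohomology (\cite{Br}, VII.7), we have $H^j_G(\Omega_s;\ell^pG)=0$ for $j\le k$. Therefore the map
\begin{equation}\label{last}
H^k_G(\Omega,\Omega_s;\ell^pG)\to H^k_G(\Omega;\ell^pG)=H^k(G;\ell^pG)
\end{equation}
is bijective.

The simplices outside $\Omega_s$ are the translates of the chains with $\sigma_0=\emptyset$ and $j\ge1$. They are permuted freely, and these chains correspond to the $(j-1)$-simplices of the barycentric subdivision $L'$ of $L$. Up to the sign of the boundary operator we get
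\[C_\ast(\Omega,\Omega_s)=\Z[G]\otimes_{\Z[\pi]}C_{\ast-1}(L').\]
So the left side of (\ref{last}) is $H^{k-1}_\pi(L;\ell^pG)$.

The map (\ref{last}) is induced by a chain map $P_\ast\to C_\ast(\Omega)\to C_\ast(\Omega,\Omega_s)$, where $P_\ast$ is a resolution of $\Z$ by finitely generated free $\Z[G]$-modules. Hence it is continuous. Its composition with the bijection of Lemma \ref{cells} is the required map. \qed

\end{document}
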